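\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\ep}{\epsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Islands of almost global stability for the Einstein-Klein-Gordon system in Anti-de Sitter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
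We prove that the lowest mode of Anti-de Sitter is surrounded by an island of almost global stability for the spherically symmetric Einstein-Klein-Gordon system in $1+3$ dimensions with Dirichlet boundary conditions. For almost every mass above the Breitenlohner-Freedman bound and every $N$, sufficiently regular data of size $\ep$ within a small relative distance $\eta\ge\ep$ of this mode do not collapse, and stay within relative distance $2\eta$, for times $\ep^{-2}\eta^{-N}$. Over these times the solution is quasi-periodic up to an error $\ep\eta^N$. The proof shows that the gravitational field of the lowest mode removes the resonances of all orders, both among the modes and between the modes and the radial light rays.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many perturbations of the Anti-de Sitter (AdS) spacetime of small size $\ep$ are observed to form a black hole after a time of order $\ep^{-2}$, whereas perturbations dominated by one linear mode appear to oscillate indefinitely. We prove that, for the Einstein equations and data near the lowest mode, the second behaviour persists for arbitrarily long polynomial times.

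\subsection{Instability of AdS}
The instability of AdS under reflecting boundary conditions was conjectured by Dafermos-Holzegel \cite{DH}. For a spherically symmetric scalar field, Bizo\'n-Rostworowski \cite{BR} observed collapse numerically and attributed it to the resonances of the linear spectrum. The resonant system that governs the time scale $\ep^{-2}$ was derived in \cite{BBGLL,CEV}. The linear frequencies are equally spaced for every value of the Klein-Gordon mass, so this mechanism cannot be removed by changing the mass, and collapse is also observed for massive fields \cite{OLC,DF}. Moschidis proved instability for null dust and for massless Vlasov matter \cite{Mo1,Mo2}.

\subsection{Islands of stability for the Einstein-Klein-Gordon system}
It was already noticed in \cite{BR} that 1-mode data behave differently. Maliborski-Rostworowski \cite{MR} computed time-periodic solutions that bifurcate from such data and found that nearby solutions do not collapse. Together with Dias-Horowitz-Marolf-Santos \cite{DHMS}, their work led to the conjecture that the 1-modes are surrounded by \emph{islands of stability}. The islands have since been studied through the resonant system \cite{GMLL}, through multi-frequency solutions \cite{CSW}, and for massive fields \cite{OLC,DF}. These works are numerical or formal.

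On the rigorous side, the problem is locally well-posed at the $H^2$ level by Holzegel-Smulevici \cite{HS}, and the Fourier coefficients of the massless system are analysed in \cite{Ch,CS3}. Energy estimates control small solutions for times $\ep^{-2}$. We know of no earlier result that establishes an island beyond this time scale.

\subsection{Long-time stability for toy models}
The closest earlier theorem is due to Chatzikaleas-Smulevici \cite{CS1}. For the cubic Klein-Gordon equation on a \emph{fixed} AdS background and conformal masses $2,\dots,9$, they proved that data within $\ep^2$ of the lowest mode stay close to it for exponentially long times. Their proof uses a theorem of Bambusi-Nekhoroshev \cite{BN}, in which an almost conserved coercive quantity controls the energy norm. This cannot suffice for the Einstein equations. They are quasi-linear, and an arbitrarily small amount of energy forms a black hole if it concentrates enough. One has to bound a higher norm, that is, to exclude a slow transfer of energy to high frequencies.

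For equations with \emph{non-resonant} linear frequencies such bounds are known for almost every value of a parameter, in the semi-linear case \cite{Bo,BG,BBGI} and for some quasi-linear equations \cite{De,BD}. For the resonant cubic Schr\"odinger equation, Faou-Gauckler-Lubich \cite{FGL} observed that a plane wave creates new frequencies which can be non-resonant. We use this idea here. In our problem the new frequencies are created by gravity, they differ from the resonant ones only by $O(\ep^2)$, and the equations are singular at the centre and at infinity.

\section{Main results}

\subsection{Self-gravitating Klein-Gordon fields in AdS}
We fix the cosmological constant to be $-3$ and consider, for a real field $\phi$,
\begin{equation}\label{EKG}
\mathrm{Ric}-\tfrac12\mathrm R\,\mathrm g-3\mathrm g=2\,d\phi\otimes d\phi-\big(|d\phi|^2_{\mathrm g}+m^2\phi^2\big)\mathrm g,\qquad \Box_{\mathrm g}\phi=m^2\phi .
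\end{equation}
We write $m^2=\Delta(\Delta-3)$ with $\Delta>3/2$, which is the strict Breitenlohner-Freedman bound $m^2>-9/4$. As in \cite{BR}, the metric is
\[
\mathrm g=\cos^{-2}x\,\big(-Ae^{-2\delta}dt^2+A^{-1}dx^2+\sin^2x\;\mathrm g_{\mathbb S^2}\big),\qquad 0\le x<\pi/2,
\]
and we normalize $t$ by $\delta(t,\pi/2)=0$. Dots and primes denote $\partial_t$ and $\partial_x$. Integrals without limits are in $dx$ over $(0,\pi/2)$. Set
\begin{gather*}
y=\cos^2x,\qquad \sigma=\sin x\cos x,\qquad \nu=\frac{\cos^3x}{\sin x},\qquad \lambda=\Delta-1,\qquad V=\frac{\lambda(\lambda-1)}{y},\\
D=\partial_x-\sigma^{-1},\qquad L=D^*D+m^2/y=-\partial_x^2+V .
\end{gather*}
The radial speed of light is $c=Ae^{-\delta}$. The unknown is $u=(\psi,p)$, where $\psi=\phi\tan x$ and $p=\dot\psi/c$. With the densities $\cE=(D\psi)^2+p^2$ and $\cF=\cE+m^2\psi^2/y$, the radial Einstein equations with a regular centre are solved by
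\begin{equation}\label{metric}
\delta=\int_x^{\pi/2}\nu\cE,\qquad \cN=\int_0^xe^{-\delta}\cF,\qquad c=e^{-\delta}-\nu\cN .
\end{equation}
As usual, \eqref{EKG} then reduces to the wave equation, which reads
\begin{equation}\label{main}
\dot u=X(u):=\big(cp,\;-cL\psi+c'D\psi-b\psi\big),\qquad b=m^2\cot x\;\cN .
\end{equation}
Its linear part is $\cA_0(\psi,p)=(p,-L\psi)$. It is reversible under $p\mapsto-p$. It is also Hamiltonian: varying \eqref{metric} gives, for the total mass $H=\frac12\cN(\pi/2)$,
\begin{equation}\label{ham}
dH(u)w=\Omega(X(u),w),\qquad \Omega\big((\chi,q),(\tilde\chi,\tilde q)\big)=\int(\chi\tilde q-q\tilde\chi).
\end{equation}

\subsection{Sobolev spaces and compatible data}
The Dirichlet condition selects the Friedrichs extension of $L$ on $L^2(0,\pi/2)$. It has an orthonormal basis of eigenfunctions $e_j$, $j\ge0$, with eigenvalues $\omega_j^2$, where
\[
\omega_j=\Delta+2j .
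\]
With $\mathbf e_j=\frac12(e_j,i\omega_je_j)$ we have $\cA_0\mathbf e_j=i\omega_j\mathbf e_j$. We define the mode amplitudes $a_j$ and the spaces $\cH^k$ by
\[
u=\sum_{j\ge0}(a_j\mathbf e_j+\bar a_j\bar{\mathbf e}_j),\qquad \|u\|_k^2=\sum_{j\ge 0}\omega_j^{2k}|a_j|^2 .
\]
Thus $\cH^1$ is the energy space, and $\Omega$ puts $\cH^k$ and $\cH^{1-k}$ in duality. By a solution we mean $u\in C(\cH^2)\cap C^1(\cH^1)$. Distances are measured in $\cH^2$.

Higher regularity involves non-linear compatibility conditions at infinity. We call $u_0$ \emph{compatible of order $s$} if its first $s$ formal time derivatives lie in $\cH^2$. This means that there is a polynomial $\mathsf u(t)=\sum_{k=0}^su_kt^k/k!$ with $u_k\in\cH^2$ and $\dot{\mathsf u}-X(\mathsf u)=O(t^s)$ in $\cH^1$. We then put $[u_0]_s=\max_{k\le s}\|u_k\|_2$.

\subsection{Statement of the main results}
Let
\[
\Gamma_\ep=\{u:\ |a_0|=\ep,\ a_j=0\text{ for }j\ge1\}
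\]
be the linear orbit of the lowest mode with amplitude $\ep$. In Proposition \ref{nonres} we define a set $\mathcal G\subset(3/2,\infty)$ whose complement has Lebesgue measure zero.

\begin{theorem}[Main result 1: Almost global non-linear stability]\label{thm1}
Let $\Delta\in\mathcal G$ and let $N\ge1$ be an integer. There is an integer $s$ and, for every $B\ge1$, a number $\eta_0>0$ with the following property. Let $0<\ep\le\eta\le\eta_0$, and let $u_0$ be compatible of order $s$ with
\[
\dist(u_0,\Gamma_\ep)\le\ep\eta,\qquad [u_0]_s\le B\ep .
\]
Then the solution of the Einstein-Klein-Gordon system \eqref{main} with data $u_0$ exists and satisfies
\[
\dist(u(t),\Gamma_\ep)\le2\ep\eta\qquad\text{for all }|t|\le\ep^{-2}\eta^{-N}.
\]
For these times $|A-1|+|\delta|\lesssim\ep^2$ everywhere. In particular no sphere of symmetry is trapped or marginally trapped.
\end{theorem}

\begin{theorem}[Main result 2: Absence of a cascade]\label{thm2}
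In the setting of Theorem \ref{thm1} there is a quasi-periodic function $U:\mathbb R\to\cH^3$ such that, for $|t|\le\ep^{-2}\eta^{-N}$,
\[
\|u(t)-U(t)\|_2\le\ep\eta^N,\qquad \sum_{j\ge0}\omega_j^4\big(|a_j(t)|-|a_j(0)|\big)^2\le16\,\ep^2\eta^3 .
\]
\end{theorem}

\subsection{Remarks}
The choice $\eta=\ep$ gives the radius $\ep^2$ of \cite{CS1} and a lifespan beyond any given power of $1/\ep$. The same is true for the radius $\ep^{1+\theta}$ with any $0<\theta\le1$. No amplitudes and no data in the ball are excluded. By Lemma \ref{compat}, the theorems apply to $u_0=\ep v+O(\ep^3)$ for every $v$ with $\|v-(e_0,0)\|_{s+2}\le\eta/2$, where the correction only enforces compatibility.

The set $\mathcal G$ consists of irrational numbers, so the massless case $\Delta=3$ is not covered. We make no claim about exponentially long or infinite times. As in \cite{BBGI}, the data are assumed more regular than the norm in which the solution is controlled.

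\subsection{Strategy of the proofs}
A lowest mode of amplitude $\ep$ shifts $\omega_j$ by $\ep^2R_j$ and the mean speed of light by $\ep^2\bar c$. The first step is to prove that, for almost every mass, the numbers $S_j=R_j-\omega_j\bar c$ are rationally independent with polynomial lower bounds.

This one condition allows us to construct two objects to any order: a quasi-periodic approximate solution $U$ that matches the data, and a positive density that is transported by the light rays of $U$. Approximating general data by quasi-periodic solutions goes back to Bourgain \cite{Bo}. The density plays the role of the quasi-periodic null coordinates of Chatzikaleas-Smulevici \cite{CS2}.

The density shows that light rays do not focus, and it gives an energy estimate around $U$ modulo a weaker norm. It remains to bound that norm. At low time frequencies we pair the solution with the tangent vectors of the family of approximate solutions. At high time frequencies we use that the symplectic form is positive on positive frequencies. Bernier-Faou-Gr\'ebert \cite{BFG} use an almost conserved $H^{1/2}$ norm of the high modes in a related way. Since we decompose in \emph{time} frequency, we need neither a pseudo-differential calculus at the singular endpoints nor high spatial regularity.

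\subsection{Organization of the paper}
Section \ref{s3} collects the properties of $L$ and of the non-linearity. Section \ref{s4} proves the non-resonance of the Fourier coefficients. The approximate solutions are constructed in Section \ref{s5}, and their linear stability is proved in Section \ref{s6}. Section \ref{s7} contains the proof of the two theorems.

\section{The linear eigenvalue problem and the non-linearity}\label{s3}

\subsection{The linear eigenvalue problem}
Since $\lambda(\lambda-1)>-1/4$, Hardy's inequality gives $\cH^1=H^1_0\times L^2$ and $\cH^0=L^2\times H^{-1}$. Put $\ell=2j+1$. The eigenfunction $e_j$ is a multiple of $\cos^\lambda x\;C^{(\lambda)}_{\ell}(\sin x)$, with $C^{(\lambda)}_\ell$ the Gegenbauer polynomial. Equivalently,
\begin{equation}\label{ej}
e_j=N_j\tan x\;y^{\Delta/2}\,\mathsf p_j(y),\qquad N_j^2=\frac{4^{\omega_j}\,\omega_j\,\Gamma(\omega_j)^2}{\pi\,(2j+1)!\;\Gamma(2\Delta+2j-1)},
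\end{equation}
where $\mathsf p_j$ is the monic multiple of ${}_2F_1(-j,j+\Delta;\Delta-\frac12;y)$. Its coefficients are rational in $\Delta$, with poles only at integers. Clausen's formula \cite{AAR},
\[
C^{(\lambda)}_\ell(\sin x)^2=C^{(\lambda)}_\ell(1)^2\;{}_3F_2\big(-\ell,\ell+2\lambda,\lambda;\,2\lambda,\lambda+\tfrac12;\,y\big),
\]
gives
\begin{equation}\label{clausen}
e_j^2=\frac{2\omega_j}{\sqrt\pi}\sum_{k=0}^{\ell}\frac{(-1)^k}{k!\,(\ell-k)!}\,\frac{\Gamma(\ell+2\lambda+k)\,\Gamma(\lambda+k)}{\Gamma(2\lambda+k)\,\Gamma(\lambda+k+\frac12)}\;y^{\lambda+k}.
\end{equation}

\begin{lemma}[Hardy inequalities]\label{hardy}
Let $\mathbf v(u)=(D\psi,\,p,\,\psi/\cos x)$. The following maps are bounded:
\[
\mathbf v:\cH^0\to H^{-1},\qquad \mathbf v:\cH^1\to L^2,\qquad \cos x\;\mathbf v:\cH^2\to H^1_0,\qquad \cot x\;\mathbf v:\cH^3\to H^1 .
\]
\end{lemma}
\begin{proof}
The first two follow from Hardy's inequality and duality. Let $u\in\cH^k$ with $k=2,3$. Near $\pi/2$ we have $\cos x\;\psi''=\cos x\,(V\psi-L\psi)\in L^2$. Hence $\cos x\;\mathbf v\in H^1$ there, and it vanishes at $\pi/2$ because $\mathbf v\in L^2$. Near $0$ we have $\psi\in H^k$ and $p\in H^{k-1}$, and division by $x$ maps $H^{l+1}$ functions vanishing at $0$ into $H^l$. Thus $\mathbf v\in H^{k-1}$ and $\mathbf v(0)=0$. For $k=3$ we divide by $x$ once more.
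\end{proof}

\subsection{Regularity of the non-linearity}
For a pair of functions $G=(\gamma,b)$ and $w=(\chi,q)$ put
\begin{gather*}
\cL(G)w=(\gamma q,\,-\gamma L\chi+\gamma'D\chi-b\chi),\qquad |G|_1=\|\gamma\|_\infty+\|x\gamma'\|_\infty+\|b\|_\infty,\\
|G|_2=|G|_1+\|\gamma'\|_\infty,\qquad |G|_3=|G|_2+\|\gamma'/\sigma\|_\infty+\|\gamma''\|_\infty+\|b'\|_\infty .
\end{gather*}
With $G(u)=(c-1,b)$ and $\cA[u]=\cA_0+\cL(G(u))$, we have
\begin{equation}\label{dX}
X(u)=\cA[u]u,\qquad dX(u)w=\cA[u]w+\cL\big(dG(u)w\big)u .
\end{equation}

\begin{lemma}[Estimates for the metric]\label{est}
For $u$ near zero the following hold.
\begin{enumerate}
\item $\|\cL(G)w\|_{k-1}\lesssim|G|_1\|w\|_k$ for $k=1,2$, and $\|\cL(G)w\|_2\lesssim|G|_3\|w\|_3$. The form $\Omega(\cL(G)w,\tilde w)$ is symmetric.
\item For $k=2,3$, the map $G$ is even and analytic from $\cH^k$ into the norm $|\cdot|_k$, and $G(0)=0$. The map $dG$ is analytic from $\cH^2$ into the bounded operators from $\cH^1$ to the norm $|\cdot|_1$.
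\item $|dG(u)w|_1\lesssim\|u\|_3\,\|w\|_0^{1/2}\|w\|_1^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Symmetry and the case $k=1$ follow from
\[
\Omega(\cL(G)w,\tilde w)=\int\gamma\,\big(q\tilde q+D\chi D\tilde\chi+m^2\chi\tilde\chi/y\big)+b\chi\tilde\chi .
\]
For $k=2$ use $\mathbf v(w)/x\in L^2$. For the last bound use $L(\gamma q)=\gamma Lq-2\gamma'q'-\gamma''q$ and $\cos x\;D\chi\in H^1_0$.

(2) When $c$ is differentiated, the terms containing $\cE$ cancel:
\begin{equation}\label{cprime}
c'=-\nu'\cN-m^2\cot x\;e^{-\delta}\psi^2,\qquad |\nu'|\lesssim\cot^2x,\quad|\nu''|\lesssim x^{-3}.
\end{equation}
For $u\in\cH^2$, Lemma \ref{hardy} gives $|\mathbf v|^2\lesssim\tan x$. So $\delta\in W^{1,\infty}$, $|\cN|\lesssim x^2$ and $|\cN'|\lesssim\tan x$. For $u\in\cH^3$ we also have $|\mathbf v|\lesssim x$, $|\cN|\lesssim x^3$ and $|\cN'|\lesssim x^2$ near $0$. Together with \eqref{cprime} these bound $|G|_2$ and $|G|_3$. All operations involved are bounded multilinear maps or the exponential in the algebra $W^{1,\infty}$, so $G$ is analytic.

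Let a subscript $w$ denote the derivative in the direction $w$, and put $\tilde{\mathbf v}=\mathbf v(w)$. By \eqref{metric} and \eqref{cprime},
\begin{equation}\label{var}
|dG(u)w|_1\lesssim\|\delta_w\|_\infty+\|\cot x\;\cN_w\|_\infty+\|\psi\chi\|_\infty ,
\end{equation}
where $\delta_w=\int_x^{\pi/2}\nu\cE_w$ and $\cN_w=\int_0^xe^{-\delta}(\cF_w-\delta_w\cF)$. Here $\cE_w$ and $\cF_w$ are combinations of the products $v_i\tilde v_i$. By Cauchy-Schwarz, \eqref{var} is $\lesssim\|\mathbf v/x\|_{L^2}\|\tilde{\mathbf v}\|_{L^2}\lesssim\|u\|_2\|w\|_1$. Analyticity follows as before.

(3) For $0<l\le1$, the indicator function of an interval is the sum of an $H^1_0$ function of norm $O(l^{-1/2})$ and an $L^2$ function of norm $O(l^{1/2})$. Optimizing in $l$, the integral of $\tilde v_i$ over any interval is $\lesssim\|w\|_0^{1/2}\|w\|_1^{1/2}$. The same bound holds for $\|\chi\|_\infty$. By the last part of Lemma \ref{hardy}, the $BV$ norm of $\nu v_i$ is $\lesssim\|u\|_3$, and that of $e^{-\delta}v_i$ on $[0,x]$ is $\lesssim\|u\|_3\tan x$. Integrating by parts in $\delta_w$ and $\cN_w$ and using \eqref{var} proves the claim.
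\end{proof}

Thus $X=\cA_0+X_3+X_5+\cdots$, with $X_k$ homogeneous of degree $k$, is analytic near zero from $\cH^2$ to $\cH^1$ and from $\cH^3$ to $\cH^2$. Moreover $dX(u):\cH^1\to\cH^0$ is analytic in $u\in\cH^2$, and by \eqref{ham} the form $\Omega(dX(u)w,\tilde w)$ is symmetric.

\begin{lemma}[Local existence]\label{local}
If $\|u_0\|_2$ is small, then \eqref{main} has a unique solution on $[-1,1]$, and $\|u(t)\|_2\lesssim\|u_0\|_2$.
\end{lemma}
\begin{proof}
Let $\tilde u(t)$ be bounded by a small $R$ in $\cH^2$ and $R$-Lipschitz in $\cH^1$. By Lemma \ref{est}, the operators $\cA[\tilde u(t)]:\cH^2\to\cH^1$ are isomorphisms. They are skew-adjoint for the equivalent inner products $\Omega(\cA[\tilde u(t)]\,\cdot,\cdot)$ on $\cH^1$. The operators and the inner products are $O(R^2)$-Lipschitz in $t$. Under these hypotheses Kato's theorem \cite[Theorem I]{Ka}, with $S(t)=\cA[\tilde u(t)]$, gives a propagator that is strongly continuous on $\cH^1$ and on $\cH^2$, with norms at most $Ce^{CR^2|t-t'|}$.

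Map $\tilde u$ to the solution of $\dot u=\cA[\tilde u]u$ with data $u_0$. If $R$ is a large multiple of $\|u_0\|_2$, this map preserves the above class, which is closed in $C(\cH^1)$. It is a contraction there, since $\|(\cA[\tilde u_1]-\cA[\tilde u_2])u\|_1\lesssim R^2\|\tilde u_1-\tilde u_2\|_1$. The same estimate gives uniqueness.
\end{proof}

Pairing with $\cH^2$ solutions through $\Omega$ shows that every weak solution $w\in C(\cH^1)$ of $\dot w=\cA[u]w+F$, with $F\in L^1(\cH^1)$, is given by Duhamel's formula. It is therefore a limit of $\cH^2$ solutions with regular sources. This justifies the energy identities below.

\begin{lemma}[Compatible data]\label{compat}
The data with small $[u_0]_s$ are parametrized analytically by small $v\in\cH^{s+2}$, with $\|u_0-v\|_2\lesssim\|v\|_{s+2}^3$ and $[u_0]_s\lesssim\|v\|_{s+2}$.
\end{lemma}
\begin{proof}
Compatibility means that
\begin{equation}\label{jets}
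u_{k+1}=\cA_0u_k+\mathcal R_k(u_0,\dots,u_k),\qquad 0\le k<s,
\end{equation}
where $\mathcal R_k:(\cH^2)^{k+1}\to\cH^1$ is analytic and vanishes to third order. Prescribe $u_s=\cA_0^sv$. Since $\cA_0:\cH^2\to\cH^1$ is invertible, the implicit function theorem determines $u_0,\dots,u_{s-1}$.
\end{proof}

\section{The Fourier coefficients}\label{s4}

\subsection{Definition of the Fourier coefficients}
The quartic part of the Hamiltonian is
\[
H_4=-\frac12\int\nu\,\cE\cM,\qquad \cM=\int_0^x\cF .
\]
Let $h_j$ be the coefficient of $|a_0|^2|a_j|^2$ in $H_4$. Put $R_0=4h_0/\omega_0$, and $R_j=2h_j/\omega_j$ for $j\ge1$. If $\Delta$ is irrational, the average of $H_4$ along the linear flow contains only the monomials $a_ia_j\bar a_k\bar a_l$ with $i+j=k+l$. Hamilton's equations are $\dot a_j=2i\omega_j^{-1}\partial H/\partial\bar a_j$. Hence the averaged cubic vector field has the components
\begin{equation}\label{avg}
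\langle X_3\rangle_j=iR_j|a_0|^2a_j+(\text{terms at least quadratic in the modes }1,2,\dots),\qquad j\ge0 .
\end{equation}
Let $\bar c$ be the mean over $(\theta,x)$ of the quadratic part of $c$ at $u=2\re(e^{i\theta}\mathbf e_0)$. Define
\[
S_j=R_j-\omega_j\bar c .
\]
For a finitely supported integer sequence $n=(n_j)_{j\ge0}$, write $|n|=\sum|n_j|$ and $n\cdot S=\sum n_jS_j$.

\begin{prop}[Non-resonance]\label{nonres}
There is a set $\mathcal G\subset(3/2,\infty)\setminus\mathbb Q$ of full measure such that, for $\Delta\in\mathcal G$ and $r\ge1$, there is $\tau$ with
\[
|n\cdot S|\ge\big(2+\max\{j:n_j\ne0\}\big)^{-\tau}\qquad\text{whenever }0<|n|\le r .
\]
\end{prop}

In the rest of this section we divide $R_j$, $\bar c$ and $S_j$ by $N_0^2$. This does not affect the statement.

\subsection{Integral formulas}
Put $f_j=De_j$ and
\[
\bar\cE_j=\tfrac12(f_j^2+\omega_j^2e_j^2),\qquad \bar\cF_j=\bar\cE_j+\frac{m^2e_j^2}{2y},\qquad \bar\delta_j=\int_x^{\pi/2}\nu\bar\cE_j,\qquad \bar\cM_j=\int_0^x\bar\cF_j .
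\]
A subscript $*$ denotes the same quantities for $\xi=e_0/N_0=\tan x\;y^{\Delta/2}$. Since $D\xi=-\Delta\tan x\;\xi$,
\[
\bar\delta_*=\tfrac{\Delta}{4}y^\Delta,\qquad \bar\cF_*=\tfrac{\Delta}{2}(2\Delta-3)(1-y)y^{\Delta-2},\qquad \bar c=\frac2\pi\int W_0,\quad W_0:=-\bar\delta_*-\nu\bar\cM_* .
\]
We drop the index from $e_j,f_j,\omega_j$ when it is clear, and write $\langle W\rangle_j=\int We_j^2$.

\begin{lemma}[Formulas for $R_j$]\label{formulas}
For $j\ge1$,
\begin{align}
-\omega R_j&=\int\Big[\bar\delta_*\bar\cF_j+\bar\delta_j\bar\cF_*+\frac{\Delta^2y^{\Delta-1}}{\omega^2-\Delta^2}\Big(\omega^2\sigma(1-2y)\,ef+\Delta\sigma^2(f^2-\omega^2e^2)\Big)\Big],\label{Rj}\\
-\Delta R_0&=2N_0^2\int\Big[\bar\delta_*\bar\cF_*-\tfrac18\Delta^3(1-y)^2(1-2y)y^{2\Delta-2}\Big].\label{R0}
\end{align}
Moreover,
\begin{equation}\label{Rweights}
R_j=\omega\langle W_0\rangle_j-\frac{\langle W_1\rangle_j}{\omega}-\frac{\langle W_2\rangle_j}{\omega(\omega^2-\Delta^2)},\qquad j\ge1,
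\end{equation}
with weights independent of $j$. Each $W_i$ is holomorphic in $\Delta$ and analytic in $y\in(0,1]$. Near $y=0$ it has the form $y^{1/2}w(y)+y^{\Delta-1}\tilde w(y)$ with $w,\tilde w$ analytic. The second summand begins with $\frac\Delta4y^\Delta$ for $W_0$, and with $\Delta^2(\Delta-\frac{15}8)y^{\Delta-1}$ for $W_1$.
\end{lemma}
\begin{proof}
Take the linear solution $\psi=\xi\cos\theta_0+e\cos\theta_j$, $p=\dot\psi$, with $\dot\theta_i=\omega_i$. The flux identity $\dot\cM=2pD\psi$ determines the oscillating part of $\cM$. The coefficients of $\cos(\theta_j\pm\theta_0)$ in $\cE$ and in $\cM$ are
\[
fD\xi\mp\Delta\omega\,e\xi\qquad\text{and}\qquad\frac{\omega\,eD\xi\pm\Delta f\xi}{\omega\pm\Delta}.
\]
Their contribution to the mean of $\cE\cM$ over both angles is
\[
\frac{\omega^2ef\,\big((D\xi)^2-\Delta^2\xi^2\big)-\Delta^2\,\xi D\xi\,(f^2-\omega^2e^2)}{\omega^2-\Delta^2}.
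\]
The other mixed contribution is $\bar\cE_*\bar\cM_j+\bar\cE_j\bar\cM_*$. This gives \eqref{Rj}. The coefficients of $\cos2\theta_0$ are $\frac12((D\xi)^2-\Delta^2\xi^2)$ and $\frac12\xi D\xi$, which gives \eqref{R0}.

Next, the eigenvalue equation and an integration by parts give
\[
f^2=(ef)'+\Big(\omega^2-\frac{m^2}{y}\Big)e^2,\qquad \int g\,ef=\langle\mathcal Tg\rangle_j,\quad \mathcal Tg:=-\frac{g'}2-\frac g\sigma .
\]
Writing $\int\bar\delta_j\bar\cF_*=\int\nu\bar\cM_*\bar\cE_j$, we obtain \eqref{Rweights} with
\[
W_1=\mathcal T\Big[\Delta^2\sigma y^{\Delta-1}\big(\tfrac54-2y\big)-\tfrac12(\nu\bar\cM_*)'\Big]-\frac{m^2}{2y}\,\nu\bar\cM_* ,
\]
and with $W_2$ equal to $y^{\Delta-1}$ times a polynomial in $(y,\Delta)$. All boundary terms vanish. We have used
\[
(y^a)'=-2a\sigma y^{a-1},\qquad \mathcal T(\sigma y^a)=\big(a-\tfrac12-(a+1)y\big)y^a .
\]
The function $\nu\bar\cM_*$ is even and analytic at $x=0$, hence analytic at $y=1$. Near $y=0$,
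\[
\nu\bar\cM_*=\bar\cM_*(\pi/2)\,y^{3/2}(1-y)^{-1/2}-\tfrac\Delta2y^\Delta\big(1+O(y)\big),
\]
with an analytic last factor. The stated structure follows. The leading coefficients are $-\frac\Delta4+\frac\Delta2$ for $W_0$ and $\frac34\Delta^2(\Delta-\frac32)+\frac14m^2\Delta$ for $W_1$.
\end{proof}

\begin{remark}
For $\Delta=3$, with the factor $N_0^2=32/\pi$ restored, \eqref{R0} gives $R_0=-135/(4\pi)$. Passing to proper time at the centre adds $72/\pi$. The sum is the frequency shift $153/(4\pi)$ found in \cite{BR}.
\end{remark}

\subsection{Linear independence}
\begin{lemma}[No identical resonances]\label{indep}
If $n\ne0$, the analytic function $\Delta\mapsto n\cdot S$ is not identically zero.
\end{lemma}
\begin{proof}
If $e=\varphi(y)\tan x$, then $e^2=(1-y)\varphi^2/y$, $f^2=4(1-y)^2\varphi_y^2$ and $\sigma ef=-2(1-y)^2\varphi\varphi_y$. Also $\bar\delta_j=\frac14\int_0^y(4y(1-y)\varphi_y^2+\omega^2\varphi^2)\,dy$. Inserting \eqref{ej} into \eqref{Rj} and \eqref{R0} therefore gives
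\begin{equation}\label{poly}
R_j=N_j^2\int y^{2\Delta-2}\,\mathsf q_j(y),\qquad\text{where}\quad\int y^a=\frac{\sqrt\pi\;\Gamma(a+\frac12)}{2\,\Gamma(a+1)} .
\end{equation}
Here $\mathsf q_j$ is a polynomial of degree at most $2j+3$. Its coefficients are rational in $\Delta$, with poles only at integers. For $j\ge1$ only the last term of \eqref{Rj} contributes to $y^{2j+3}$, and the coefficient is
\[
-\frac1\omega\cdot\frac{2\Delta^2\omega^3-2\Delta^3\omega^2}{\omega^2-\Delta^2}=-\frac{2\Delta^2\omega}{\omega+\Delta}.
\]

Suppose that $n\cdot R\equiv(n\cdot\omega)\bar c$. By \eqref{ej} and \eqref{poly}, each $R_j$ is a rational function times $N_0^2\,\Gamma(2\Delta-\frac32)/\Gamma(2\Delta-1)$. This common factor is asymptotic to a constant times $\Delta$ as $\Delta\to\infty$. If $n\cdot\omega\not\equiv0$, then $\bar c$ would vanish or be comparable to an integer power of $\Delta$. But
\[
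-\frac\pi2\bar c=\frac\Delta4\int y^\Delta+\int\Big(\bar\cF_*\int_x^{\pi/2}\nu\Big),\qquad 0\le\int_x^{\pi/2}\nu\lesssim1+|\log x| ,
\]
so that $\Delta^{1/2}\lesssim|\bar c|\lesssim\Delta^{1/2}\log\Delta$. Hence $n\cdot\omega\equiv0$ and $n\cdot R\equiv0$. In particular the largest index $k$ in the support of $n$ is at least $1$.

Continue $n\cdot R/N_0^2$ meromorphically to $\Delta=-k-\frac12$. By \eqref{ej}, the ratios $N_j^2/N_0^2$ with $j\le k$ are finite and non-zero there. All the exponents $a$ in \eqref{poly} become negative integers, so their integrals vanish, except for the top exponent of $R_k$, which becomes $0$. Its coefficient is not zero. Thus $n_k=0$, a contradiction.
\end{proof}

\subsection{Asymptotic expansion}
\begin{lemma}[Large indices]\label{asym}
Let $\Delta_0>3/2$ with $2\Delta_0\notin\mathbb Z$, and let $K\ge1$. On a complex disc around $\Delta_0$ we have, uniformly as $j\to\infty$,
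\[
S_j=\sum_{p\ge1}\big(v_p(\Delta)+\tilde v_p(\Delta)\log j\big)j^{-p}+j^{-2\Delta}\sum_{p\ge0}g_p(\Delta)j^{-p}+O(j^{-K}).
\]
The sums are finite, the coefficients are holomorphic, and $g_0\not\equiv0$.
\end{lemma}
\begin{proof}
Let $W$ be one of the weights $W_i$. Split it into its Taylor polynomial of large degree $\mathsf P$ at $y=1$ and a remainder $\tilde W$.

The orthonormal Gegenbauer polynomials obey a three-term recurrence whose squared coefficients are
\[
\frac{\ell(\ell+2\lambda-1)}{4(\ell+\lambda)(\ell+\lambda-1)}=\frac14+O(\ell^{-2}).
\]
Hence $\langle y^k\rangle_j$ is rational in $(j,\Delta)$ for large $j$. Up to $O(j^{-2})$ it equals its value for $\lambda=1$, which is $\frac2\pi\int y^k$.

For the remainder put $\mathfrak m(z)=\int\tilde Wy^z=\frac12\int_0^1\tilde W(1-y)^{-1/2}y^{z-1/2}dy$. This is bounded for $\re z\ge0$. It continues meromorphically with at most simple poles at $z=-a-\frac12$, where $a\in\frac12\mathbb N_0\cup(\Delta-1+\mathbb N_0)$. Integration by parts shows that it is $O(|z|^{-\mathsf P})$ at infinity in vertical strips. We claim that
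\[
\langle\tilde W\rangle_j=\frac{2\omega}{\sqrt\pi}\,\frac1{2\pi i}\int_{\re z=1/4}\frac{\Gamma(\omega+z)}{\Gamma(\omega+1-z)}\,\frac{\Gamma(\lambda-z)}{\Gamma(\lambda+z)}\,\frac{\Gamma(z)}{\Gamma(z+\frac12)}\;\mathfrak m(z)\,dz .
\]
Indeed, $\omega=\lambda+\ell$, so the product of the first two quotients is a rational function of size $O(1/|z|)$. We may close the contour to the right, and the residues at $z=\lambda+k$, $0\le k\le\ell$, reproduce \eqref{clausen}.

Now move the contour to a line $\re z=-\beta$ that avoids the poles, and take $\mathsf P>2\beta+2$ and $j$ large. By Stirling's formula the first quotient is $O(j^{-2\beta-1})$ on this line, and the product of the other two is $O(|z|^{2\beta})$. So the new integral contributes $O(j^{-2\beta})$. The poles that we cross contribute as follows.
\begin{itemize}
\item The pole $z=0$ gives exactly $\frac2\pi\int\tilde W$.
\item The poles of $\mathfrak m$ at $-\frac12,-\frac32,\dots$ are cancelled by $1/\Gamma(z+\frac12)$.
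\item The poles at $-1,-2,\dots$ are at most double. By Stirling's series they give terms $j^{-p}$ and $j^{-p}\log j$ with $p\ge2$.
\item The poles with $a\in\Delta-1+\mathbb N_0$ give terms $j^{-2a-1-p}$. If the second summand of $W$ begins with $w_ay^a$, the first of these terms is
\[
w_a\Theta(a)(2j)^{-2a-1},\qquad \Theta(a)=\frac{\Gamma(\lambda+a+\frac12)\,\Gamma(-a-\frac12)}{\sqrt\pi\;\Gamma(\lambda-a-\frac12)\,\Gamma(-a)} .
\]
\end{itemize}
Insert these expansions into \eqref{Rweights}. The term $\omega\bar c$ cancels in $S_j$, and we obtain the stated form. Since $\Theta(\Delta)/\Theta(\Delta-1)=-3\Delta(4\Delta-3)/(4\Delta+2)$,
\[
4^{\Delta}g_0=\tfrac\Delta4\Theta(\Delta)-\Delta^2\big(\Delta-\tfrac{15}8\big)\Theta(\Delta-1)=-\Delta^2\,\frac{8\Delta^2-5\Delta-12}{4(2\Delta+1)}\;\Theta(\Delta-1)\not\equiv0 .\qedhere
\]
\end{proof}

\subsection{Small divisors}
The term $j^{-2\Delta}$ comes from conformal infinity. It separates large indices, because its exponent depends on the mass.

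\begin{lemma}[Comparable indices]\label{high}
Let $r\ge1$ and $0<\vartheta<1$. For almost every $\Delta$ there are $\tau$ and $J_0$ such that $|n\cdot S|\ge J^{-\tau}$ for every integer $J\ge J_0$ and every $n$ supported in $[J^\vartheta,J]$ with $0<|n|\le r$.
\end{lemma}
\begin{proof}
It suffices to consider $\Delta<\Delta_1$ for a fixed $\Delta_1$. Put $\tau_1=2\Delta_1+r^2+1$ and apply Lemma \ref{asym} with $K=\tau_1/\vartheta$. Let $d$ be the dimension of the span of the functions $v_p,\tilde v_p$. Let $T$ be the monic differential operator in $\Delta$ of order $d$ that annihilates this span. Its coefficients are holomorphic away from the zeros of a Wronskian. After discarding countably many masses, we may work on a compact interval $I$ inside the disc on which neither this Wronskian nor $g_0$ vanishes.

Write $j=J^t$ with $\vartheta\le t\le1$. By Cauchy's estimates, for $0\le k<r$,
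\[
\partial_\Delta^kTS_j=j^{-2\Delta}(-2\log J)^{d+k}\varphi_k(t)+O(J^{-\tau_1}).
\]
Here $\varphi_k$ depends on $J$ and $\Delta$, and $\varphi_k\to g_0(\Delta)t^{d+k}$ in $C^r([\vartheta,1])$ as $J\to\infty$, uniformly on $I$.

Let $j_i=J^{t_i}$, $1\le i\le l\le r$, be the support of $n$. Taking divided differences shows that, uniformly in the $t_i$,
\[
\frac{\det\big(\varphi_{k-1}(t_i)\big)_{1\le i,k\le l}}{\prod_{i<i'}(t_{i'}-t_i)}=g_0^l\prod_it_i^d+o(1).
\]
We have $|t_i-t_{i'}|\ge(J\log J)^{-1}$, so the inverse of this matrix has norm $O(J^{r^2})$. The vector $(n_{j_i}j_i^{-2\Delta})_i$ has norm at least $J^{-2\Delta_1}$. Hence $\max_{k<r}|\partial_\Delta^kT(n\cdot S)|\gtrsim J^{1-\tau_1}$, and for large $J$
\[
\max_{k<d+r}|\partial_\Delta^k(n\cdot S)|\ge J^{-\tau_1}\qquad\text{on }I .
\]
The derivatives of $n\cdot S$ up to order $d+r$ are bounded uniformly in $J$. So $I$ splits into $O(J^{\tau_1})$ intervals, on each of which one derivative of order less than $d+r$ has modulus at least $J^{-\tau_1}/2$. Recall that if $|F^{(k)}|\ge a$ on an interval and $k\geq1$, then $\{|F|\le\varepsilon\}$ has measure at most $C_k(\varepsilon/a)^{1/k}$. For large $\tau$, the set $\{\Delta\in I:|n\cdot S|<J^{-\tau}\}$ therefore has measure $O(J^{-r-2})$. There are $O(J^r)$ choices of $n$, and the Borel-Cantelli lemma concludes.
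\end{proof}

\begin{proof}[Proof of Proposition \ref{nonres}]
Let $\mathcal G$ consist of the irrational $\Delta$ at which $n\cdot S\ne0$ for all $n\ne0$ and Lemma \ref{high} holds for all $r$ and all rational $\vartheta$. It has full measure by Lemmata \ref{indep} and \ref{high}. Fix $\Delta\in\mathcal G$. By Lemma \ref{asym}, $|S_j|\le C(2+j)^{-1/2}$.

We argue by induction on $r$, the case $r=0$ being empty. Let $\tau'$ be an exponent for $r-1$. Choose $Q>1$ with $Cr(2+j)^{-Q/2}\le\frac12(2+j)^{-\tau'}$ for all $j\ge0$. Let $j_1<\dots<j_l$ be the support of $n$.

If $2+j_{i+1}\ge(2+j_i)^Q$ for some $i$, the indices up to $j_i$ contribute at least $(2+j_i)^{-\tau'}$ in modulus, and the others at most half of that. Otherwise $2+j_1\ge(2+j_l)^{Q^{-r}}$. Then Lemma \ref{high} applies, with $J=j_l$ and a rational $\vartheta<Q^{-r}$, as soon as $j_l$ is large. Only finitely many $n$ remain, and for these $n\cdot S\ne0$.
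\end{proof}

\section{Existence of approximate quasi-periodic solutions}\label{s5}

From now on $\Delta\in\mathcal G$ is fixed, and $R_j,\bar c,S_j$ have their original normalization.

\subsection{Formal series}
Let $J\ge2$ be an integer. We use an angle $\theta$ and small variables $\kappa\in\mathbb R$ and $\zeta=(\zeta_1,\dots,\zeta_{J^2})\in\mathbb C^{J^2}$. The monomial $\mathfrak z=e^{in_0\theta}\kappa^l\zeta^\alpha\bar\zeta^{\alpha'}$ has \emph{degree} $l+|\alpha|+|\alpha'|$ and \emph{index} $n=(n_0,\alpha-\alpha')$. For a frequency vector $\varpi$ put $\partial_\varpi\mathfrak z=i(n\cdot\varpi)\mathfrak z$.

A superscript $(k)$ denotes the part of degree $k$ of a formal series. We call a series \emph{admissible} if this part involves only indices with $|n|\le C_k$ and has coefficients of norm at most $J^{C_k}$, where $C_k$ is independent of $J$.

We extend $c$ evenly to the circle $\mathbb T=\mathbb R/\pi\mathbb Z$, which unfolds the reflections of the light rays. If $u\in\cH^3$, the extension lies in $W^{2,\infty}(\mathbb T)$, since $c'$ vanishes at both ends.

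\begin{prop}[Formal solutions]\label{formal}
There are a real admissible series $\mathbf a$ with values in $\cH^3$, and real admissible series $\tilde R_j=R_j+\cdots$, $0\le j\le J^2$, in $\kappa$ and the $|\zeta_i|^2$, such that $\tilde\omega_j=\omega_j+\kappa\tilde R_j$ and $\mathbf a$ satisfy
\begin{equation}\label{formaleq}
\partial_{\tilde\omega}\mathbf a=\cA_0\mathbf a+\sum_{k\ge1}\kappa^kX_{2k+1}(\mathbf a).
\end{equation}
Up to multiples of $\kappa$ and terms of degree at least two, $\mathbf a=2\re(e^{i\theta}\mathbf e_0+\sum\zeta_j\mathbf e_j)$.

There is also a real admissible series $\rho=1+\cdots$ with values in $W^{2,\infty}(\mathbb T)$ such that
\begin{equation}\label{transport}
\partial_{\tilde\omega}\rho=(c\rho)',\qquad c=c(\sqrt\kappa\,\mathbf a).
\end{equation}
The series $\rho^\circ=\rho|_{\kappa=0}$ consists of multiples of $\mathfrak z\,e^{i(n\cdot\omega)x}$ with $n\cdot\omega\in2\mathbb Z$.
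\end{prop}
\begin{proof}
Write \eqref{formaleq} as
\[
(\partial_\omega-\cA_0)\mathbf a=\kappa\mathbf F,\qquad \mathbf F=\sum_{k\ge1}\kappa^{k-1}X_{2k+1}(\mathbf a)-\partial_{\tilde R}\mathbf a .
\]
Let $\Pi$ be the projection onto the kernel of $\partial_\omega-\cA_0$. This kernel is spanned by the terms $\mathfrak z\mathbf e_j$ with $n\cdot\omega=\omega_j$ and their conjugates. We have to solve
\begin{equation}\label{split}
(1-\Pi)\mathbf a=\kappa(\partial_\omega-\cA_0)^{-1}(1-\Pi)\mathbf F,\qquad \Pi\mathbf F=0 .
\end{equation}
We look for $\mathbf a$ in which every $\mathfrak z\mathbf e_j$ has a real coefficient. By reversibility, the corresponding coefficients of $\mathbf F$ are then purely imaginary. At step $k$ we determine $\mathbf a^{(k)}$, $\tilde R_0^{(k)}$, and $\tilde R_j^{(k-1)}$ for $j\ge1$.

Because of the factor $\kappa$, the first equation of \eqref{split} gives $(1-\Pi)\mathbf a^{(k)}$ in terms of earlier steps. Since $\Delta$ is irrational, the non-zero numbers $n\cdot\omega\pm\omega_j$ with $|n|\le C_k$ are bounded away from zero independently of $J$. So the inverse maps $\cH^2$ to $\cH^3$ with norm $O(J^2)$, which restores the derivative lost by $X$.

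In degree $0$, the second equation holds by \eqref{avg}. In degree $1$ we take $\Pi\mathbf a^{(1)}=2\re\sum\zeta_j\mathbf e_j$. The terms linear in $\zeta$ then cancel by \eqref{avg}. What remains is a multiple of $\kappa e^{i\theta}\mathbf e_0$ and its conjugate, which we remove by the choice of $\tilde R_0^{(1)}$.

Let $k\ge2$. Denote the components of $\Pi\mathbf a^{(k)}$ along the $\mathbf e_j$ by $e^{i\theta}\beta_0,\beta_1,\beta_2,\dots$. On the range of $\Pi$ we have $\Pi X_3=\langle X_3\rangle$. By \eqref{avg} the equations are therefore
\begin{align*}
iR_j\beta_j-\partial_R\beta_j-i\tilde R_j^{(k-1)}\zeta_j&=\text{known},\qquad j\ge1,\\
iR_0(\beta_0+\bar\beta_0)-\partial_R\beta_0-i\tilde R_0^{(k)}&=\text{known},
\end{align*}
where $\zeta_j=0$ for $j>J^2$. Consider a term $\mathfrak z\mathbf e_j$ in the kernel, and let $n'$ be its index with $1$ subtracted from the $j$-th entry. Then $j\lesssim J^2$ and $n'\cdot\omega=0$. Hence $\mathsf d:=n'\cdot R=n'\cdot S$.

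If $n'=0$, we give this term the coefficient zero and solve for $\tilde R_j$. The solution is real and depends only on $\kappa$ and the $|\zeta_i|^2$. If $n'\ne0$, then $|\mathsf d|\ge J^{-C_k}$ by Proposition \ref{nonres}. For $j\ge1$ we divide by $\mathsf d$. For $j=0$, the coefficients in $\beta_0$ of a monomial and of its conjugate are coupled by the matrix
\[
\begin{pmatrix}R_0-\mathsf d&R_0\\R_0&R_0+\mathsf d\end{pmatrix},
\]
whose determinant is $-\mathsf d^2$. Each step preserves reality and loses only a fixed power of $J$. This proves the first part.

Next write $c=1+\kappa c_1$, so that \eqref{transport} reads
\[
(\partial_\omega-\partial_x)\rho=\kappa\big((c_1\rho)'-\partial_{\tilde R}\rho\big).
\]
The kernel of $\partial_\omega-\partial_x$ is spanned by the terms $\mathfrak z\,e^{i(n\cdot\omega)x}$ with $n\cdot\omega\in2\mathbb Z$, that is, with $\sum n_j=0$. Off the kernel we solve an ordinary differential equation in $x$. This gains one derivative and one factor $\kappa$, and loses a power of $J$.

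Multiplication by $e^{il\theta}$ with $l\ne0$ destroys the condition $\sum n_j=0$. So only the mean $\bar c$ of $c_1^{(0)}$ acts from the kernel to the kernel. In the projected equation of degree $k$, the unknown coefficient of $\mathfrak z\,e^{i(n\cdot\omega)x}$ is thus multiplied by
\[
i(\bar c\;n\cdot\omega-n\cdot R)=-i\,n\cdot S .
\]
For $n\ne0$ we divide, using Proposition \ref{nonres}. For $n=0$ the equation holds automatically, because $(c_1\rho)'$ has zero mean in $x$ and $\partial_{\tilde R}$ annihilates monomials of index zero. In that case we take the coefficient to be zero for $k\ge1$.
\end{proof}

\subsection{Choice of the parameters}
Fix $N$, put
\[
M=20N+4,
\]
and truncate $\mathbf a$, $\tilde R$ and $\rho$ at degree $M+4$. Below, $J^C$ stands for one of finitely many powers of $J$ whose exponents depend only on $\Delta$ and $N$. We set
\[
J=\lceil\eta^{-\varsigma}\rceil,\qquad s=\lceil M/\varsigma\rceil,
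\]
with $\varsigma=\varsigma(\Delta,N)>0$ so small that all these powers are at most $\eta^{-1/8}$. Implicit constants may depend on $\Delta,N,B$, and $\eta_0$ is chosen last.

Let $P$ and $P_\flat$ be the projections onto the modes $j\le J^2$ and $j\le J$. Put
\[
\mathcal D=\{z\in P\cH^1:\dist(z,\Gamma_\ep)<4\ep\eta\}.
\]
For $z\in\mathcal D$ with amplitudes $z_j$, evaluate the truncated series at $e^{i\theta}=z_0/|z_0|$, $\kappa=|z_0|^2$ and $\zeta_j=z_j/|z_0|$. Define
\[
\mathbf U(z)=|z_0|\,\mathbf a,\qquad Z(z)_j=i\tilde\omega_jz_j,\qquad \mathbf E=d\mathbf U\cdot Z-X(\mathbf U).
\]
The flow of $Z$ is $z_j(t)=e^{i\tilde\omega_jt}z_j$ with constant $\tilde\omega_j$. It preserves $\mathcal D$ and $P_\flat\cH^1$.

On $\mathcal D$ we have $|\zeta_j|\lesssim\eta$ and $\kappa\lesssim\ep^2\le\eta^2$. After truncation, the errors in \eqref{formaleq} and \eqref{transport} are $\kappa$ times terms of degree at least $M+4$. The Taylor tails of $X$ and $c$ are controlled by analyticity. Admissibility therefore gives, with differentials measured on $(P\cH^1,\|\cdot\|_1)$,
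\begin{equation}\label{Ubounds}
\begin{gathered}
\|\mathbf U(z)-z\|_3\le\ep\eta^{3/2},\qquad \|d\mathbf U-\mathrm{Id}\|_3\le\eta^{3/4},\qquad \|\mathbf E\|_2+\ep\|d\mathbf E\|_2\le\ep^3\eta^{M+1},\\
|\tilde\omega_j-\omega_j|+\ep|d\tilde\omega_j|\le\ep^2J^C .
\end{gathered}
\end{equation}
Along an orbit put $U(t)=\mathbf U(z(t))$, $E(t)=\mathbf E(z(t))$ and $c_U=c(U)$. In the same way, for all $t\in\mathbb R$,
\begin{gather}
\dot U=X(U)+E,\qquad \|U\|_3+\|\dot U\|_3\lesssim\ep,\qquad \|E\|_2+\|\dot E\|_2\le\ep^3\eta^M,\label{Ut}\\
\|\rho^\circ-1\|_{C^4}\le\eta^{1/2},\qquad \|\rho-\rho^\circ\|_{W^{2,\infty}}+\|(\partial_t-\partial_x)\rho^\circ\|_{C^3}\lesssim\ep^2,\label{rho1}\\
\|\dot\rho-(c_U\rho)'\|_\infty\le\ep^2\eta^M.\label{rho2}
\end{gather}

\subsection{Matching the initial data}
\begin{prop}[Approximation of the data]\label{match}
If $u_0$ is as in Theorem \ref{thm1}, there is $z\in\mathcal D\cap P_\flat\cH^1$ with $\|u_0-\mathbf U(z)\|_2\lesssim\ep\eta^M$.
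\end{prop}
\begin{proof}
By \eqref{Ubounds} and the contraction principle, there is $z\in P_\flat\cH^1$ within $\ep\eta$ of $P_\flat u_0$ such that $P_\flat\mathbf U(z)=P_\flat u_0$. We show that the other modes match as well.

Along the orbit of $z$, the monomials in $\mathbf U$ have time frequencies $O(J)$. So $U$ and $E$ extend holomorphically to $|\operatorname{Im}t|\le1/J$, with the same bounds up to constants. With $U_k=\partial_t^kU(0)$, Cauchy's estimates give $\|U_k\|_2\lesssim\ep J^k$ and $\|\partial_t^kE(0)\|_2\lesssim\ep\eta^MJ^k$ for $k\le s$. Put
\[
w_k=J^{-k}(u_k-U_k),\qquad \mathfrak r=\ep^2\max_{k\le s}\|w_k\|_2+\ep\eta^M .
\]
Subtract from \eqref{jets} the corresponding relation for $U$, and rescale time by $J$. We find
\[
\|Jw_{k+1}-\cA_0w_k\|_1\lesssim\mathfrak r,\qquad k<s .
\]
We read this forwards on the low modes and backwards on the high modes:
\[
\|P_\flat w_{k+1}\|_2\lesssim\|P_\flat w_k\|_2+\mathfrak r,\qquad \|(1-P_\flat)w_k\|_2\lesssim\|(1-P_\flat)w_{k+1}\|_2+\mathfrak r .
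\]
Since $P_\flat w_0=0$, we obtain
\begin{equation}\label{chain}
\|P_\flat w_s\|_2\lesssim\mathfrak r,\qquad \max_k\|w_k\|_2\lesssim\|(1-P_\flat)w_s\|_2+\mathfrak r .
\end{equation}

Let $\mathsf K=J^{-s}\max_j\omega_j^s|z_j|$. Consider a monomial of $\mathbf U(z)-z$, and let $j$ be the largest index of an amplitude that occurs in it. It has size $\lesssim J^C\eta|z_j|$ and time frequency $O(\omega_j)$. Hence
\[
J^{-s}\|U_s-\partial_t^sz(0)\|_2\le\eta^{1/2}\mathsf K,\qquad\text{whereas}\qquad J^{-s}\|\partial_t^sz(0)\|_2\gtrsim\mathsf K .
\]
Also $J^{-s}\|u_s\|_2\le B\ep\eta^M$. The first part of \eqref{chain} now gives $\mathsf K\lesssim\mathfrak r$. As $(1-P_\flat)z(t)=0$, it follows that $\|(1-P_\flat)w_s\|_2\lesssim\mathfrak r$. By the second part, $\max_k\|w_k\|_2\lesssim\mathfrak r$. Absorbing the term with the factor $\ep^2$ completes the proof.
\end{proof}

From now on $z(t)$, $U(t)$ and $\rho(t)$ refer to this orbit.

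\section{Stability for the linearized equation}\label{s6}

\subsection{Energies adapted to the light rays}
\begin{lemma}[Energy estimate modulo a weaker norm]\label{energy}
For $k\in\{0,1\}$ there are time-dependent quadratic forms $Q_k\asymp\|\cdot\|_1^2$ with the following property. Let $u\in C(\cH^2)\cap C^1(\cH^1)$ satisfy $\|u-U\|_2\le\ep\eta^{N+1}$ on a time interval. Let $w\in C(\cH^1)$ solve
\[
\dot w=\cA[u]w+k\,\frac{\dot c_U}{c_U}\,w+\ep^2F,\qquad F\in L^1_{\mathrm{loc}}(\cH^1).
\]
Then
\[
\Big|\frac d{dt}Q_k(w)\Big|\lesssim\ep^2\|w\|_1\big(\eta^{N+1}\|w\|_1+\|w\|_0+\|F\|_1\big).
\]
\end{lemma}
\begin{proof}
Let $w=(\chi,q)$ and $w_\pm=q\pm\chi'$. For a function $h$ on $\mathbb T$ with even and odd parts $h_e$ and $h_o$, define
\begin{align*}
Q[h](w)&=\frac14\int\big(h(x)w_+^2+h(-x)w_-^2\big)+\frac12\int h_eV\chi^2,\\
\mathsf B[h](w)&=\frac12\int(2Vh_o'+V'h_o)\chi^2=\lambda(\lambda-1)\int\Big(\frac{h_o}{\cos x}\Big)'\frac{\chi^2}{\cos x}.
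\end{align*}
We use the same letters for the associated bilinear forms. We have $Q[1]=\frac12\|\cdot\|_1^2$ and $|Q[h](w)|\lesssim\|h\|_\infty\|w\|_1^2$. Since $h_o$ is odd about $\pi/2$,
\begin{equation}\label{Bbound}
|\mathsf B[h](w)|\lesssim\|h'\|_{W^{1,\infty}}\|w\|_1\|w\|_0,\qquad |\mathsf B[h](w)|\lesssim\|h'\|_{C^2}\|w\|_0^2 .
\end{equation}

\emph{Step 1: the basic identity.} Let $c=c(u)$, and suppose first that $\dot\chi=cq$ and $\dot q=(c\chi')'-cV\chi$. Then $\dot w_\pm=\pm(cw_\pm)'-cV\chi$, and integration by parts gives
\begin{equation}\label{identity}
\frac d{dt}Q[h](w)=Q[\dot h-ch'+c'h](w)+\frac12\int c\,(2Vh_o'+V'h_o)\chi^2 .
\end{equation}
The boundary flux is $c\,[h_eq\chi'+\frac12h_o(q^2+\chi'^2-V\chi^2)]$. For $w\in\cH^2$ its quotient by $\sigma$ is integrable, so it tends to zero along sequences approaching both ends. A source $\tilde F$ adds $2Q[h](w,\tilde F)$ to \eqref{identity}. The identity extends to $w\in C(\cH^1)$ by the remark after Lemma \ref{local}.

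\emph{Step 2: the weight.} Put
\[
\alpha=k\dot c_U/c_U,\qquad h=\rho^{-1-2k}c_U^{-2k},\qquad h^\circ=(\rho^\circ)^{-1-2k}.
\]
By Lemma \ref{est} we have $|G(U)|_3\lesssim\ep^2$, $\|\alpha\|_{W^{1,\infty}}\lesssim\ep^2$ and $|G(u)-G(U)|_2\lesssim\ep^2\eta^{N+1}$. Together with \eqref{rho2} this gives
\[
\|\dot h-ch'+c'h+2\alpha h\|_\infty\lesssim\ep^2\eta^{N+1}.
\]
The equation for $w$ differs from that of Step 1 by three terms. The first is $(0,-(c'/\sigma+b)\chi)$, whose $\cH^1$ norm is $\lesssim\ep^2(\|w\|_0+\eta^{N+1}\|w\|_1)$. The second is $\alpha w$, and $2Q[h](w,\alpha w)=Q[2\alpha h](w)+O(\ep^2\|w\|_1\|w\|_0)$. The third is $\ep^2F$.

In the last term of \eqref{identity} we replace $c$ by $1$ and $h$ by $h^\circ$. By \eqref{rho1} and the pointwise bound behind the first part of \eqref{Bbound}, this costs $O(\ep^2\|w\|_1\|w\|_0)$. Thus $\frac d{dt}Q[h](w)=\mathsf B[h^\circ](w)$, up to errors allowed by the lemma.

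\emph{Step 3: removing $\mathsf B[h^\circ]$.} For $g\in C^4(\mathbb T)$ put $g^t=g(\cdot+t)$ and $\mathsf f(t)=Q[g^t](e^{t\cA_0}w)$. By \eqref{identity} with $c=1$, we have $\dot{\mathsf f}(t)=\mathsf B[g^t](e^{t\cA_0}w)$. The function $\mathsf f$ is almost periodic, with frequencies in the discrete set $2\mathbb Z+\{0,\pm2\Delta\}$.

Fix a real Schwartz function $\varphi$ of integral one whose Fourier transform vanishes at the non-zero points of this set. Define
\[
\mathsf C[g](w)=\int_{\mathbb R}\varphi(t)\big(\mathsf f(t)-\mathsf f(0)\big)\,dt .
\]
By \eqref{Bbound}, $|\mathsf C[g](w)|\lesssim\|g'\|_{C^2}\|w\|_0^2$. The sum $Q[g](w)+\mathsf C[g](w)$ is the mean of $\mathsf f$, so it is invariant under $(g,w)\mapsto(g^t,e^{t\cA_0}w)$. Differentiating at $t=0$ gives
\[
\mathsf C[g'](w)+2\mathsf C[g](w,\cA_0w)=-\mathsf B[g](w).
\]
Take $g=h^\circ$. We have $\|(\partial_t-\partial_x)h^\circ\|_{C^3}\lesssim\ep^2$ and $\|\dot w-\cA_0w\|_0\lesssim\ep^2(\|w\|_1+\|F\|_1)$. Hence $\frac d{dt}\mathsf C[h^\circ](w)=-\mathsf B[h^\circ](w)$, up to allowed errors. The form $Q_k=Q[h]+\mathsf C[h^\circ]$ satisfies the estimate, and it is coercive by \eqref{rho1}.
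\end{proof}

\subsection{The damped equation}
Let $\cA(t)=dX(U(t))$. By \eqref{dX} and Lemma \ref{est}, it is a bounded perturbation of $\cA[U]$ of size $O(\ep^2)$ on $\cH^1$. It therefore has a propagator $\Phi(t,t')$, and for some $C_1\ge1$
\begin{equation}\label{crude}
\|\Phi(t,t')\|_{\cH^1\to\cH^1}\lesssim e^{C_1\ep^2|t-t'|/2}.
\end{equation}
We write $\nn{\cdot}_k$ for the norm of $L^2(\mathbb R;\cH^k)$.

\begin{prop}[A priori estimate]\label{resolvent}
Let $\eta^N\le\mu\le C_1$. Suppose that $v\in C(\cH^1)$, that $v,F\in L^2(\mathbb R;\cH^1)$, and that
\[
\dot v+\ep^2\mu v=\cA(t)v+\ep^2F .
\]
Then $\nn v_1\le\eta^{-7N-1}\nn F_1$.
\end{prop}
\begin{proof}
\emph{Step 1: reduction to a weak norm.} Apply Lemma \ref{energy} to $e^{\ep^2\mu t}v$, with $k=0$ and $u=U$. We put the last term of \eqref{dX} into the source and bound it by Lemma \ref{est}(3). Integrating over $\mathbb R$ gives
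\[
\mu\nn v_1^2\lesssim\eta^{N+1}\nn v_1^2+\nn v_1^{3/2}\nn v_0^{1/2}+\nn v_1\nn F_1 ,
\]
and therefore
\begin{equation}\label{step1}
\nn v_1\lesssim\eta^{-2N}\nn v_0+\eta^{-N}\nn F_1 .
\end{equation}

\emph{Step 2: low time frequencies.} Put
\[
\mathfrak e=\nn F_1+\eta^M\nn v_1,\qquad \cP(t)=\ep^{-2}\sum_{k=1}^MdX_{2k+1}(U(t)),\qquad \Psi(t)=d\mathbf U(z(t)).
\]
Then
\begin{equation}\label{veq}
\dot v+\ep^2\mu v=\cA_0v+\ep^2\cP v+\ep^2\tilde F,\qquad \nn{\tilde F}_0\lesssim\mathfrak e .
\end{equation}
The form $\Omega(\cP\cdot,\cdot)$ is symmetric, and $\cP:\cH^k\to\cH^{k-1}$ is uniformly bounded for $k=1,2$. By duality this also holds for $k=0$, and by interpolation for $k=\frac12$. Since $z(t)$ is supported on the modes $j\le J$, both $\cP$ and $\Psi$ are finite sums of exponentials in $t$, with frequencies in $[-\tau_0,\tau_0]$ for some $\tau_0\lesssim J$. Note that $\Psi$ nevertheless acts on all the modes $j\le J^2$.

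Differentiating the definition of $\mathbf E$ gives $\dot\Psi+\Psi\,dZ=\cA\Psi+d\mathbf E$. By the symmetry of $\Omega(\cA\cdot,\cdot)$, the linear form $\Lambda(t)=\Omega(v(t),\Psi(t)\,\cdot)$ on $P\cH^1$ satisfies
\[
\dot\Lambda+\ep^2\mu\Lambda+\Lambda\circ dZ=\ep^2\Omega(F,\Psi\,\cdot)+\Omega(v,d\mathbf E\,\cdot).
\]
The right-hand side is $O(\ep^2\mathfrak e)$ in $L^2(\mathbb R)$. By \eqref{Ubounds}, the differential of the time $t$ flow of $Z$ has norm $\lesssim1+\ep^2J^C|t|$. Duhamel's formula from $t=-\infty$ then gives
\[
\|\Lambda\|_{L^2(\mathbb R)}\lesssim J^C\eta^{-2N}\mathfrak e .
\]

Let $v_\tau$ be the part of $v$ with time frequencies in $[-\tau,\tau]$. On $P\cH^1$ we have $\Omega(v,\cdot)=\Lambda-\Omega(v,(\Psi-\mathrm{Id})\,\cdot)$, and the norm of this linear form is $\|Pv\|_0$. Hence
\[
\nn{Pv_\tau}_1\lesssim J^C\eta^{-2N}\mathfrak e+J^2\eta^{3/4}\nn{v_{\tau+\tau_0}}_1 .
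\]
For $|\tau'|\le J^2$, the operator $(i\tau'+\ep^2\mu-\cA_0)^{-1}(1-P)$ maps $\cH^0$ to $\cH^1$ with norm at most $2$. So \eqref{veq} and Plancherel's theorem give
\[
\nn{(1-P)v_\tau}_1\lesssim\mathfrak e+\ep^2\nn{v_{\tau+\tau_0}}_1,\qquad \tau\le J^2 .
\]
Adding the two bounds, $\nn{v_\tau}_1\le CJ^C\eta^{-2N}\mathfrak e+\eta^{1/2}\nn{v_{\tau+\tau_0}}_1$. We iterate this $2M$ times, which is allowed because $2M\tau_0\le J^2$. The result is
\begin{equation}\label{step2}
\nn{v_{\tau_0}}_1\lesssim J^C\eta^{-2N}\mathfrak e .
\end{equation}

\emph{Step 3: positive time frequencies.} Let $v^+$ be the part of $v$ with positive time frequencies. The commutator of this projection with $\cP$ only sees $v_{\tau_0}$. Thus \eqref{veq} and \eqref{step2} give
\begin{equation}\label{vplus}
\dot v^++\ep^2\mu v^+=(\cA_0+\ep^2\cP)v^++\ep^2F^+,\qquad \nn{F^+}_0\lesssim J^C\eta^{-2N}\mathfrak e .
\end{equation}
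Let $\pi_+$ and $\pi_-$ be the projections onto the complex spans of the $\mathbf e_j$ and of the $\bar{\mathbf e}_j$. On $\bar{\mathbf e}_j$, at a time frequency $\tau'>0$, the symbol $i\tau'+\ep^2\mu+i\omega_j$ has modulus at least $\omega_j$. Therefore
\[
\nn{\pi_-v^+}_{1/2}\lesssim\ep^2\nn{v^+}_{1/2}+\nn{F^+}_0 .
\]
The Hermitian form
\[
i\Omega(w,\bar w)=\|\pi_+w\|_{1/2}^2-\|\pi_-w\|_{1/2}^2
\]
is conserved by $\cA_0+\ep^2\cP$. Differentiating it along \eqref{vplus} and integrating over $\mathbb R$, we obtain
\[
\mu\,\big|\nn{\pi_+v^+}_{1/2}^2-\nn{\pi_-v^+}_{1/2}^2\big|\lesssim\nn{F^+}_0\nn v_1 .
\]
Since $v$ is real, the last two estimates imply
\[
\nn v_0^2\lesssim\nn{v^+}_{1/2}^2\lesssim\eta^{-N}\nn{F^+}_0\nn v_1+\nn{F^+}_0^2 .
\]
With \eqref{step1} this yields $\nn v_1\lesssim\eta^{-5N}\nn{F^+}_0+\eta^{-N}\nn F_1\lesssim J^C\eta^{-7N}\mathfrak e$. As $M>7N+1$, the term $\eta^M\nn v_1$ in $\mathfrak e$ is absorbed.
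\end{proof}

\subsection{The linearized flow}
\begin{prop}[Polynomial bound]\label{flow}
For $0\le t-t_0\le\ep^{-2}\eta^{-N}$ we have $\|\Phi(t,t_0)\|_{\cH^1\to\cH^1}\lesssim\eta^{-7N-1}$.
\end{prop}
\begin{proof}
Define
\[
\mathcal K_\mu F(t)=\ep^2\int_{-\infty}^te^{-\ep^2\mu(t-t')}\Phi(t,t')F(t')\,dt' .
\]
By \eqref{crude}, $\mathcal K_{C_1}$ is bounded on $L^2(\mathbb R;\cH^1)$. Suppose that $\mathcal K_\mu$ is bounded for some $\mu\in[\eta^N,C_1]$. By Proposition \ref{resolvent} its norm is then at most $\eta^{-7N-1}$. Expanding the exponential gives $\mathcal K_{\mu-\vartheta}=\sum_{k\ge0}\vartheta^k\mathcal K_\mu^{k+1}$ on compactly supported functions. So $\mathcal K_{\mu-\vartheta}$ is bounded for $0\le\vartheta\le\frac12\eta^{7N+1}$. After finitely many steps we reach $\mu=\eta^N$.

Fix this $\mu$ and $w_0\in\cH^1$. Let $w(t)=e^{-\ep^2\mu(t-t_0)}\Phi(t,t_0)w_0$, and let $F$ be $w$ cut off to the interval $[t_0,t_0+\ep^{-2}]$. Then $\mathcal K_\mu F=w$ after that interval, and $\nn F_1\lesssim\ep^{-1}\|w_0\|_1$. Hence
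\[
\|w\|_{L^2((t_0,\infty);\cH^1)}\lesssim\ep^{-1}\eta^{-7N-1}\|w_0\|_1 .
\]
By \eqref{crude}, $\|w(t)\|_1\lesssim\ep\|w\|_{L^2((t,t+\ep^{-2});\cH^1)}$. Finally, the damping factor is at least $1/e$ for the stated times.
\end{proof}

\section{Non-linear stability}\label{s7}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By reversibility it suffices to consider $t\ge0$. Let $u$ be the solution given by Lemma \ref{local}, and put $w=u-U$. By Proposition \ref{match}, $\|w(0)\|_2\lesssim\ep\eta^M$. Assume that
\begin{equation}\label{boot}
\|w(t)\|_2\le\ep\eta^{M/2}\qquad\text{on }[0,T],\quad T\le\ep^{-2}\eta^{-N}.
\end{equation}
We shall improve this bound.

\emph{Step 1: the energy norm.} Since $X:\cH^2\to\cH^1$ is odd and analytic,
\[
\|\dot w-\cA(t)w\|_1\lesssim\ep\|w\|_2^2+\|E\|_1\lesssim\ep^3\eta^M .
\]
Duhamel's formula and Proposition \ref{flow} give
\[
\|w\|_1\lesssim\mathsf Y:=\ep\eta^{M-8N-1}.
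\]

\emph{Step 2: the time derivative.} Let $v=\dot w$. We have $v=\cA[U]w+\cL(G(u)-G(U))u-E$, and $|G(u)-G(U)|_1\lesssim\ep\|w\|_1$ by Lemma \ref{est}. Hence
\begin{equation}\label{vw}
\|v-\cA[U]w\|_1\lesssim\mathsf Y,\qquad \|v\|_0\lesssim\mathsf Y,\qquad \|w\|_2\lesssim\|v\|_1+\mathsf Y,\qquad \|v(0)\|_1\lesssim\mathsf Y .
\end{equation}
Differentiating the equations for $u$ and $U$ gives, in $\cH^0$,
\[
\dot v=\cA[u]v+\underbrace{\cL\big(G(u)-G(U)\big)\dot U}_{\mathrm I}+\underbrace{\cL\big(dG(u)\dot u-dG(U)\dot U\big)u}_{\mathrm{II}}+\underbrace{\cL\big(dG(U)\dot U\big)w}_{\mathrm{III}}-\dot E .
\]
First, $\|\mathrm I\|_1\lesssim\ep^2\mathsf Y$. Next,
\[
dG(u)\dot u-dG(U)\dot U=dG(U)v+\big(dG(u)-dG(U)\big)v+\big(dG(u)-dG(U)\big)\dot U .
\]
We bound the first term by Lemma \ref{est}(3). By Lemma \ref{est}(2), the symmetric form $d^2G$ is bounded on $\cH^2\times\cH^1$ with values in the norm $|\cdot|_1$. So the other two terms are $\lesssim\|w\|_2\|v\|_1$ and $\lesssim\|\dot U\|_2\|w\|_1$. Thus
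\[
\|\mathrm{II}\|_1\lesssim\ep^2\big(\|v\|_1^{1/2}\mathsf Y^{1/2}+\eta^{M/2}\|v\|_1+\mathsf Y\big).
\]
The term $\mathrm{III}$ is of top order. With $\alpha=\dot c_U/c_U$, $b_U=b(U)$ and $w=(\chi,q)$,
\[
\mathrm{III}-\alpha\cA[U]w=\big(0,\ (\dot c_U'-\alpha c_U')D\chi-(\dot b_U-\alpha b_U)\chi\big).
\]
By \eqref{vw} it follows that $\|\mathrm{III}-\alpha v\|_1\lesssim\ep^2\mathsf Y$.

We can now apply Lemma \ref{energy} with $k=1$. Writing $Q=Q_1(v)$ and using Young's inequality,
\[
\dot Q\le C\ep^2\big(\eta^{N+1}Q+Q^{3/4}\mathsf Y^{1/2}+Q^{1/2}\mathsf Y\big)\le\ep^2\eta^NQ+C\ep^2\eta^{-3N}\mathsf Y^2 .
\]
Gronwall's inequality gives $Q\lesssim\eta^{-4N}\mathsf Y^2$ on $[0,T]$. By \eqref{vw} and the choice $M=20N+4$,
\[
\|w\|_2\lesssim\ep\eta^{M-10N-1}=\ep\eta^{M/2+1}.
\]
For small $\eta_0$ this improves \eqref{boot}. By continuity and Lemma \ref{local}, the solution exists and satisfies \eqref{boot} up to $T=\ep^{-2}\eta^{-N}$.

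\emph{Step 3: conclusion.} The function $U$ is quasi-periodic, so \eqref{boot} gives the first estimate of Theorem \ref{thm2}. By \eqref{Ubounds} we also have $\|u(t)-z(t)\|_2\le2\ep\eta^{3/2}$. The moduli $|z_j(t)|$ are constant, which gives the second estimate. Since
\[
\dist(u,\Gamma_\ep)^2=\omega_0^4(|a_0|-\ep)^2+\sum_{j\ge1}\omega_j^4|a_j|^2,
\]
we obtain $\dist(u(t),\Gamma_\ep)\le\ep\eta+4\ep\eta^{3/2}\le2\ep\eta$.

Finally $\|u\|_2\lesssim\ep$, so $\delta$ and $1-A=e^\delta\nu\cN$ are $O(\ep^2)$ by the proof of Lemma \ref{est}. The area radius $r=\tan x$ then satisfies $\mathrm g(\nabla r,\nabla r)=A/\cos^2x>0$. This completes the proof.
\end{proof}

\end{document}
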